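\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathrm H}
\newcommand{\SSS}{\mathfrak S}
\newcommand{\MM}{\mathfrak M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\title{The Goldbach exceptional set:\\
an exponent of \(1/3\) for the Hardy--Littlewood formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that no Dirichlet \(L\)-function vanishes to the right of some
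fixed line \(\Rea s=\theta<1\). We prove that the Hardy--Littlewood
formula for the number of Goldbach representations then holds, with a
power-saving error term, for all but \(O(X^{1/3+\varepsilon})\) integers
up to \(X\). Under the same hypothesis, which follows from the \(7/8\)
theorem of OpenAI, Pintz and Alth\"ofer obtained the exponent \(7/12\) for
the existence of a representation. The best exponent in the literature is
\(1/2\), even under the generalized Riemann hypothesis. Under the latter
hypothesis we also show that the fourth moment of the error term is
\(O(X^{13/3+\varepsilon})\). The main step bounds a bilinear sum, weighted
by an arbitrary set, in terms of the mean square of the prime exponential
sum near the fractions with one denominator.
\end{abstract}

\section{Introduction and results}

For a positive integer \(n\), put
\[
 R(n)=\sum_{u+v=n}\Lambda(u)\Lambda(v),\qquad
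 \SSS(n)=\sum_{q\geq1}\frac{\mu(q)^2c_q(n)}{\varphi(q)^2},\qquad
 \Delta(n)=R(n)-n\SSS(n),
\]
where \(c_q\) is Ramanujan's sum. The singular series \(\SSS(n)\) vanishes
for odd \(n\) and exceeds \(1\) for even \(n\). Let \(E(X)\) be the number
of even \(n\in[4,X]\) that have no representation as a sum of two primes.
Our subject is the larger exceptional set counted by
\[
 E_\delta(X)=\#\{n\leq X:\ |\Delta(n)|>n^{1-\delta}\}\qquad(\delta>0).
\]
An even \(n\) without a representation has \(R(n)\ll\sqrt n(\log n)^2\), so
\begin{equation}\label{eq:compare}
 E(X)\leq E_\delta(X)+O_\delta(1).
\end{equation}

In 1924 Hardy and Littlewood \cite{HL} deduced from the generalized Riemann
hypothesis (GRH) that
\begin{equation}\label{eq:HL}
 \sum_{n\leq X}|\Delta(n)|^2\ll_\varepsilon X^{5/2+\varepsilon},
\end{equation}
which gives \(E_\delta(X)\ll X^{1/2+2\delta+\varepsilon}\). The first
unconditional power saving for \(E(X)\) is due to Montgomery and Vaughan
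\cite{MV}, and Pintz \cite{Pintz} later reached the exponent \(0.72\).

For \(1/2\leq\theta<1\), we follow Pintz and Alth\"ofer \cite{PA} in writing
\(\HH_\theta\) for the statement
\[
 L(s,\chi)\neq0\quad\text{for every Dirichlet character \(\chi\) and
 every \(s\) with }\Rea s>\theta .
\]
Using the exponential-sum bound of Maynard, Pandey, and Radziwi{\l}{\l}
\cite{MPR}, they showed that any \(\HH_\theta\) implies
\(E(X)\ll X^{7/12+\varepsilon}\). For \(\theta<2/3\) they found smaller
exponents, which decrease to \(1/2\) with \(\theta\). Li and Liu \cite{LL}
then reached the exponent \(1/2\) for all \(\theta<11/12\), and their
estimates also give the asymptotic formula outside a set of size
\(X^{1/2+\varepsilon}\). The hypothesis \(\HH_{7/8}\) is a theorem of OpenAI
\cite{OAI}. A proof of \(\HH_{1/2}\), which is GRH, has since been announced
by Alp\"oge; see \cite{Banks,Liu}.

By Cauchy's inequality, \eqref{eq:HL} bounds the sum of \(|\Delta(n)|\)
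over a set \(\EE\subset[1,X]\) by \(X^{5/4+\varepsilon}|\EE|^{1/2}\). We
lower \(5/4\) to \(7/6\), at the cost of a second term that still saves a
power of \(X\). Put
\begin{equation}\label{eq:kappa}
 \kappa=\kappa(\theta)=\max\left\{\frac35-\theta,\ \frac{1-\theta}{25}\right\},
 \qquad\text{so that}\quad 0<\kappa\leq\frac1{10}.
\end{equation}

\begin{theorem}[Arbitrary sets]\label{thm:main}
Assume \(\HH_\theta\) for a fixed \(1/2\leq\theta<1\). For every set \(\EE\)
of integers in \([1,X]\) and every \(\varepsilon>0\),
\begin{equation}\label{eq:main}
 \sum_{n\in\EE}|\Delta(n)|\ll_{\theta,\varepsilon}
 X^{7/6+\varepsilon}|\EE|^{1/2}+X^{1-\kappa+\varepsilon}|\EE|.
\end{equation}
Consequently, for every fixed \(0<\delta<\kappa\),
\begin{equation}\label{eq:count}
 E_\delta(X)\ll_{\theta,\delta,\varepsilon}X^{1/3+2\delta+\varepsilon},
\end{equation}
and in particular \(E(X)\ll_{\theta,\varepsilon}X^{1/3+\varepsilon}\).
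\end{theorem}

\begin{corollary}[Use of the zero-free theorems]\label{cor:main}
The theorem \(\HH_{7/8}\) of \cite{OAI} gives \eqref{eq:count} for
\(0<\delta<1/200\). GRH gives \eqref{eq:count} for \(0<\delta<1/10\).
\end{corollary}

The proof of Theorem~\ref{thm:main} uses only \(\HH_\theta\) and classical
results. It does not need \cite{MPR} or \cite{LL}. We also prove two
refinements. In the first the hypothesis on the zeros is stronger.

\begin{theorem}[Moments of the error term]\label{thm:moment}
Assume GRH. For every fixed \(p\geq11/3\) and every \(\varepsilon>0\),
\[
 \sum_{n\leq X}|\Delta(n)|^p\ll_{p,\varepsilon}X^{p+1/3+\varepsilon}.
\]
\end{theorem}

The second takes the additive structure of \(\EE\) into account. Let
\(T_j(\EE)\) be the number of solutions of
\(n_1+\dots+n_j=n_{j+1}+\dots+n_{2j}\) with all \(n_i\in\EE\).

\begin{theorem}[Sets with few additive relations]\label{thm:thin}
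In the setting of Theorem~\ref{thm:main}, for every fixed integer
\(j\geq1\),
\[
 \sum_{n\in\EE}|\Delta(n)|\ll_{\theta,j,\varepsilon}
 X^{1+\varepsilon}\bigl(X^{1/3}T_j(\EE)\bigr)^{1/(2j)}
 +X^{1-\kappa/j+\varepsilon}|\EE|.
\]
\end{theorem}

By \eqref{eq:main}, the Hardy--Littlewood formula holds for almost all
members of \emph{any} set of \(X^{1/3+\varepsilon}\) integers in
\((X/2,X]\). For intervals this threshold goes back to Mikawa \cite{Mikawa}
(for prime pairs) and Perelli and Pintz \cite{PP}, and Matom\"aki,
Radziwi{\l}{\l}, and Tao \cite{MRT} lowered it to \(8/33\). Those papers
estimate the mean square of the prime exponential sum on one short arc,
which is the natural quantity when \(\EE\) is an interval.

For a general set we place an exponential sum over \(\EE\) in the minor-arc
integral, as Br\"udern, Kawada, and Wooley do in \cite{BKW}. We then
decompose only one of the two prime sums. A bilinear piece whose shorter
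variable has size \(A\) is treated by a weighted Cauchy inequality of the
kind used in Schur's test. The diagonal terms are acceptable once \(|\EE|\)
is somewhat larger than \(A\). The other terms involve the second prime sum
only where \(s\alpha\) is close to an integer, for a single \(s\ll X/A\).
There a zero-density estimate for one modulus applies.

\section{Major and minor arcs}

Throughout, \(\HH_\theta\) is assumed, \(X\) is large, \(\LL=\log X\),
\(e(t)=\exp(2\pi it)\), \(d(n)\) is the divisor function, and \(\|t\|\) is
the distance from \(t\) to the nearest integer. We write \(U\lessapprox V\)
if \(|U|\ll_\eta X^\eta V\) for every \(\eta>0\). Implied constants may
depend on \(\theta\) and on other fixed parameters.

Fix a smooth function \(\omega:\mathbb R\to[0,1]\) that is supported in
\([3/2,2X]\), equals \(1\) on \([2,X]\), and satisfies
\(u^i\omega^{(i)}(u)\ll_i1\) for all \(i\geq0\). Its total variation is
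\(O(1)\). Put
\[
 F(\alpha)=\sum_m\Lambda(m)\omega(m)e(m\alpha),\qquad
 W(s,\beta)=\int_0^\infty\omega(u)e(u\beta)u^{s-1}\dd u,\qquad
 I(\beta)=W(1,\beta).
\]
Then \(I(\beta)\ll\min(X,|\beta|^{-1})\), and for \(1\leq n\leq X\),
\begin{equation}\label{eq:parseval}
 R(n)=\int_0^1F(\alpha)^2e(-n\alpha)\dd\alpha,\qquad
 \int_0^1|F(\alpha)|^2\dd\alpha\ll X\LL.
\end{equation}
Let \(P=X^{1/3}\). The major arcs \(\MM\subset\mathbb R/\mathbb Z\) consist
of the points
\[
 \frac aq+\beta,\qquad 1\leq a\leq q\leq P,\quad (a,q)=1,\quad
 |\beta|\leq\frac P{qX}.
\]
Distinct fractions give disjoint arcs, because \(2P^2<X\). The complement of
\(\MM\) is denoted by \(\mm\).

\subsection{The zero-density input}

For a primitive character \(\chi\), let \(N(\sigma,T,\chi)\) be the number of
nontrivial zeros \(\rho\) of \(L(s,\chi)\), with multiplicity, such that
\(\Rea\rho\geq\sigma\) and \(|\Ima\rho|\leq T\). A star on a character sum
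restricts it to primitive characters. Put
\[
 D(\sigma)=\min\left\{1,\ \frac{12}5(1-\sigma)\right\}.
\]
For \(1/2\leq\sigma\leq1\), \(q,Q\geq1\), \(T\geq2\), and \(\eta>0\), we have
\begin{align}
 \sum_{r\mid q}\ \sideset{}{^*}\sum_{\chi\bmod r}N(\sigma,T,\chi)
 &\ll_\eta(qT)^{D(\sigma)+\eta},\label{eq:huxley}\\
 \sum_{r\leq Q}\ \sideset{}{^*}\sum_{\chi\bmod r}N(\sigma,T,\chi)
 &\ll_\eta(Q^2T)^{25D(\sigma)/24+\eta}.\label{eq:montgomery}
\end{align}
The first estimate combines the count of all zeros with Huxley's exponent
\(12(1-\sigma)/5\) \cite{Huxley}; see also \cite[Section~1]{CGL}. The second
follows from \cite[Theorem~12.2]{Montgomery}, where the exponent is
\(3(1-\sigma)/(2-\sigma)\) for \(\sigma\leq4/5\) and \(2(1-\sigma)/\sigma\)
for \(\sigma\geq4/5\). Both are at most \(\min\{1,5(1-\sigma)/2\}\).

For \(1/2\leq\sigma\leq\theta\), the definition \eqref{eq:kappa} gives
\[
 2\sigma-1+\frac45D(\sigma)
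 =1-2\max\left\{\frac35-\sigma,\ \frac{1-\sigma}{25}\right\}\leq1-2\kappa.
\]
Since \(0\leq D(\sigma)\leq1\), it follows that
\begin{equation}\label{eq:numerical}
 X^{2\sigma-1}Y^{D(\sigma)}\leq X^{1-2\kappa}\bigl(1+YX^{-4/5}\bigr)
 \qquad(1/2\leq\sigma\leq\theta,\ Y\geq1).
\end{equation}

\subsection{A mean square near rational points}

Define
\[
 J(q,\xi)=\sum_{\substack{1\leq a\leq q\\(a,q)=1}}\int_{-\xi}^{\xi}
 \left|F\!\left(\frac aq+\beta\right)
       -\frac{\mu(q)}{\varphi(q)}I(\beta)\right|^2\dd\beta.
\]
The next lemma is a standard use of the explicit formula and Plancherel's
theorem; compare the treatment of the major arcs in \cite{LL}.

\begin{lemma}\label{lem:J}
For \(1\leq q\leq X\) and \(0<\xi\leq1\),
\begin{equation}\label{eq:Jone}
 J(q,\xi)\lessapprox X^{1-2\kappa}\left(1+\frac{q(1+X\xi)}{X^{4/5}}\right).
\end{equation}
Moreover,
\begin{equation}\label{eq:Jall}
 \sum_{q\leq P}J\!\left(q,\frac P{qX}\right)\lessapprox X^{1-2\kappa}.
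\end{equation}
\end{lemma}

\begin{proof}
Fix a small \(\eta>0\), put \(T=X^\eta(1+X\xi)\), and let \(|\beta|\leq\xi\).
For a nontrivial zero \(\rho\), write \(\gamma=\Ima\rho\) and
\(\sigma_\rho=\max(1/2,\Rea\rho)\).

\paragraph{One primitive character.}
Let \(\chi\) be primitive, of conductor \(r\leq X\). Integrate the explicit
formula for \(\psi(u,\chi)\) \cite[Theorems~12.5 and~12.10]{MVbook} against
the derivative of \(\omega(u)e(u\beta)\). This gives
\[
 \sum_m\Lambda(m)\chi(m)\omega(m)e(m\beta)
 =\mathbf1_{r=1}I(\beta)-\sum_\rho W(\rho,\beta)+O(\LL),
\]
where the error comes from the trivial zeros. Integrating by parts \(i\)
times, we find \(W(\rho,\beta)\ll_iX((1+X\xi)/|\gamma|)^i\). There are
\(O(\log(r(|t|+2)))\) zeros with \(|\gamma-t|\leq1\). On taking \(i\) large
in terms of \(\eta\), we see that the zeros with \(|\gamma|>T\) contribute
\(O_\eta(1)\).

Let \(\Psi(\beta,\chi)=\sum_{|\gamma|\leq T}W(\rho,\beta)\). This is the
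Fourier transform of \(\omega(u)\sum_{|\gamma|\leq T}u^{\rho-1}\). By
Plancherel's theorem and the same local count of zeros,
\begin{align}
 \int_{\mathbb R}|\Psi(\beta,\chi)|^2\dd\beta
 &\leq\int_1^{2X}\biggl|\sum_{|\gamma|\leq T}u^{\rho-1}\biggr|^2\dd u\notag\\
 &\ll\LL\sum_{|\gamma|,|\gamma'|\leq T}
   \frac{X^{\sigma_\rho+\sigma_{\rho'}-1}}{1+|\gamma-\gamma'|}
 \ll\LL^3\sum_{|\gamma|\leq T}X^{2\sigma_\rho-1}.\label{eq:plancherel}
\end{align}

\paragraph{Passage to additive characters.}
The prime powers that are not coprime to \(q\) have total weight
\(O(\LL^2)\) in all our sums. Expand \(e(am/q)\) in characters modulo \(q\),
and let \(\chi^*\) be the primitive character inducing \(\chi\). Then
\[
 F\!\left(\frac aq+\beta\right)-\frac{\mu(q)}{\varphi(q)}I(\beta)
 =-\frac1{\varphi(q)}\sum_{\chi\bmod q}\tau(\overline\chi)\chi(a)
   \bigl(\Psi(\beta,\chi^*)+O(\LL^2)\bigr)+O(\LL^2),
\]
and the error inside the sum does not depend on \(a\). If \(\chi\) has
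conductor \(r\), its Gauss sum satisfies \(|\tau(\overline\chi)|^2\leq r\).
Orthogonality in \(a\) and \eqref{eq:plancherel} therefore give
\begin{equation}\label{eq:Jzeros}
 J(q,\xi)\lessapprox q\xi+\sum_{r\mid q}\frac r{\varphi(q)}\
 \sideset{}{^*}\sum_{\chi\bmod r}\ \sum_{|\gamma|\leq T}X^{2\sigma_\rho-1}.
\end{equation}

\paragraph{Counting the zeros.}
The zeros are symmetric about the critical line, and
\(\sigma_\rho\leq\theta\). Divide \([1/2,\theta]\) into \(O(\LL)\) pieces of
length at most \(1/\LL\). For any family of primitive characters this gives
\[
 \sum_\chi\sum_{|\gamma|\leq T}X^{2\sigma_\rho-1}
 \ll\LL\max_{1/2\leq\sigma\leq\theta}X^{2\sigma-1}\sum_\chi N(\sigma,T,\chi).
\]
Now \eqref{eq:Jone} follows from \eqref{eq:Jzeros}, \eqref{eq:huxley}, and
\eqref{eq:numerical} with \(Y=qT\), since \(\eta\) is arbitrary. The term
\(q\xi\) is acceptable because \(1-2\kappa\geq4/5\).

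For \eqref{eq:Jall}, take \(\xi=P/(qX)\) in \eqref{eq:Jzeros}. The terms
\(q\xi\) sum to at most \(1\). When \(r\mid q\) we have \(T\leq2X^\eta P/r\),
and \(\sum_{q\leq P,\ r\mid q}r/\varphi(q)\lessapprox1\). Split the
conductors into ranges \(Q/2<r\leq Q\), and apply \eqref{eq:montgomery} at
height \(4X^\eta P/Q\). The quantity \(Q^2T\) there is \(O(X^\eta P^2)\).
Finally use \eqref{eq:numerical} with \(Y=P^{25/12}=X^{25/36}\leq X^{4/5}\).
\end{proof}

\subsection{The contribution of the major arcs}

\begin{lemma}\label{lem:major}
Uniformly for \(1\leq n\leq X\),
\[
 \Delta(n)-\int_{\mm}F(\alpha)^2e(-n\alpha)\dd\alpha\lessapprox X^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
On \(\MM\), put \(V(a/q+\beta)=\mu(q)I(\beta)/\varphi(q)\). Then
\(\int_\MM|V|^2\ll X\LL\), and \(\int_\MM|F-V|^2\lessapprox X^{1-2\kappa}\)
by \eqref{eq:Jall}. Cauchy's inequality and \eqref{eq:parseval} give
\(\int_\MM|F^2-V^2|\lessapprox X^{1-\kappa}\).

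By Fourier inversion,
\[
 \int_{\mathbb R}I(\beta)^2e(-n\beta)\dd\beta
 =\int_0^n\omega(u)\omega(n-u)\dd u=n+O(1),
\]
and the range \(|\beta|>P/(qX)\) contributes \(O(qX/P)\). Hence
\[
 \int_\MM V(\alpha)^2e(-n\alpha)\dd\alpha
 =\sum_{q\leq P}\frac{\mu(q)^2c_q(n)}{\varphi(q)^2}
   \left(n+O\!\left(\frac{qX}P\right)\right).
\]
We have \(\sum_{q\leq Q}|c_q(n)|\leq\sum_{q\leq Q}(q,n)\leq Q\,d(n)\) and
\(\varphi(q)\gg_\eta q^{1-\eta}\). Summation over dyadic ranges shows that
the error terms, and also the terms \(q>P\) of \(n\SSS(n)\), total
\(\lessapprox X/P=X^{2/3}\).
\end{proof}

\subsection{The minor arcs near the fractions with one denominator}

For \(A\geq1\), put
\[
 w_A(t)=\min\left(1,\frac1{A\|t\|}\right).
\]

\begin{lemma}\label{lem:one}
For \(1\leq A\leq X\) and every integer \(1\leq s\leq X\),
\[
 \int_\mm|F(\alpha)|^2w_A(s\alpha)\dd\alpha
 \lessapprox X^{1-2\kappa}\left(1+\frac s{X^{4/5}}+\frac{X^{1/5}}A\right).
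\]
\end{lemma}

\begin{proof}
Let \(0<\lambda\leq1\). A point with \(\|s\alpha\|\leq\lambda\) has the form
\(a/q+\beta\), where \(q\mid s\), \((a,q)=1\), and
\(|\beta|\leq\lambda/s\). If it lies in \(\mm\), then \(q>P\) or
\(|\beta|>P/(qX)\). Sum \(|I(\beta)|^2/\varphi(q)^2\) over \(a\) and
integrate over these \(\beta\). The result is \(O(X/\varphi(q))\) if
\(q>P\), and \(O(qX/(P\varphi(q)))\) if \(q\leq P\). In both cases it is
\(\lessapprox X/P\leq X^{1-2\kappa}\). Thus, by \eqref{eq:Jone},
\[
 \int\limits_{\substack{\alpha\in\mm\\\|s\alpha\|\leq\lambda}}|F(\alpha)|^2\dd\alpha
 \lessapprox\sum_{q\mid s}\left(\frac XP+J\!\left(q,\frac\lambda s\right)\right)
 \lessapprox X^{1-2\kappa}\left(1+\frac s{X^{4/5}}+\lambda X^{1/5}\right).
\]
Let \(\lambda\) run through the \(O(\LL)\) numbers \(2^i/A\leq1\) with
\(i\geq0\). Then
\(w_A(t)\leq\sum_\lambda 2(A\lambda)^{-1}\mathbf1_{\|t\|\leq\lambda}\), and
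the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

For a finite sequence \(z=(z_n)\) of complex numbers, write
\[
 K(\alpha)=\sum_nz_ne(-n\alpha),\qquad
 \|z\|_1=\sum_n|z_n|,\qquad \|z\|_2^2=\sum_n|z_n|^2.
\]

\subsection{A bilinear inequality}

The following lemma makes no assumption about primes. Its point is that the
shape of the support of \(z\) does not appear in the bound.

\begin{lemma}\label{lem:bilinear}
Let \(A\) be an integer with \(1\leq A\leq Y\). Let \(z\) be supported in
\([1,Y]\), and put \(d^*=\max_{m\leq Y}d(m)\). Let
\[
 B(\alpha)=\sum_{A\leq k<2A}\ \sum_lx_ky_le(kl\alpha),\qquad |x_k|\leq1,
\]
where \(y=(y_l)\) is any finite sequence. Then every
\(H\in L^2(\mathbb R/\mathbb Z)\) satisfies
\[
 \left(\int_0^1|KBH|\right)^2\leq\|y\|_2^2
 \left(A^2\|z\|_2^2\int_0^1|H|^2
 +Ad^*\|z\|_1^2\max_{1\leq s\leq Y/A}
   \int_0^1|H(\alpha)|^2w_A(s\alpha)\dd\alpha\right),
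\]
the maximum being taken over integers \(s\).
\end{lemma}

\begin{proof}
We may assume \(z\neq0\). All sums over \(k\) run over \(A\leq k<2A\). Define
\[
 \Theta(t)=\sum_k\frac1k\sum_{i=0}^{k-1}
   \left|K\!\left(\frac{t+i}k\right)\right|^2\geq0.
\]
For every nonnegative measurable \(h\) of period one, a change of variable
gives
\begin{equation}\label{eq:transfer}
 \sum_k\int_0^1|K(\alpha)|^2h(k\alpha)\dd\alpha=\int_0^1\Theta(t)h(t)\dd t.
\end{equation}
When \(|K|^2\) is expanded, the average over \(i\) selects the pairs
\(n\equiv n'\pmod k\). Therefore
\[
 \Theta(t)=\sum_{|s|\leq Y/A}\nu(s)e(st),\qquad
 \nu(s)=\sum_k\ \sum_{n'-n=ks}z_n\overline{z_{n'}}.
\]
A pair \(n\neq n'\) occurs for at most \(d^*\) choices of \((k,s)\). Hence
\begin{equation}\label{eq:nu}
 \nu(0)=A\|z\|_2^2,\qquad \sum_{s\neq0}|\nu(s)|\leq d^*\|z\|_1^2.
\end{equation}
In particular \(\Theta\) is a nonzero trigonometric polynomial, so it is
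positive at all but finitely many points of \(\mathbb R/\mathbb Z\).

Put \(G(t)=\sum_ly_le(lt)\), so that \(|B(\alpha)|\leq\sum_k|G(k\alpha)|\).
Apply Cauchy's inequality in the pair of variables \((k,\alpha)\), with the
weight \(\Theta(k\alpha)\):
\[
 \left(\int_0^1|KBH|\right)^2\leq
 \left(\sum_k\int_0^1|K(\alpha)|^2
     \frac{|G(k\alpha)|^2}{\Theta(k\alpha)}\dd\alpha\right)
 \left(\int_0^1|H(\alpha)|^2\sum_k\Theta(k\alpha)\dd\alpha\right).
\]
By \eqref{eq:transfer} with \(h=|G|^2/\Theta\), the first factor equals
\(\int_0^1|G|^2=\|y\|_2^2\). In the second factor, summing a geometric
series gives
\[
 \sum_k\Theta(k\alpha)=\sum_s\nu(s)\sum_ke(ks\alpha)
 \leq A\nu(0)+A\sum_{s\neq0}|\nu(s)|\,w_A(s\alpha).
\]
The lemma now follows from \eqref{eq:nu}.
\end{proof}

\subsection{Decomposing one prime sum}

\begin{lemma}\label{lem:subsum}
If finitely many numbers in \([0,1/3]\) have sum \(1\), then some of them
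have a sum in \([1/5,1/3]\).
\end{lemma}

\begin{proof}
Suppose not. Then every term is less than \(1/5\). Call a term small if it
is at most \(2/15\), and large otherwise. Adding a small term to a subsum
below \(1/5\) gives a subsum below \(1/3\), hence again below \(1/5\). So
all the small terms, together with one large term if there is any, total
less than \(1/5\). The remaining large terms total more than \(4/5\), so
there are at least five of them. Thus there are at least six large terms in
all. The two smallest of these have a sum in \((4/15,1/3]\), a
contradiction.
\end{proof}

\begin{proposition}\label{prop:minor}
Fix \(j\geq1\), and let \(z\) be supported in \([1,jX]\). Then
\[
 \int_\mm|F(\alpha)|^2|K(\alpha)|\dd\alpha
 \lessapprox X^{7/6}\|z\|_2+X^{1-\kappa}\|z\|_1.
\]
\end{proposition}

\begin{proof}
For \(m\leq2X\), Heath-Brown's identity \cite{HB} reads
\[
 \Lambda(m)=\sum_{r=1}^5(-1)^{r-1}\binom5r
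 \sum_{\substack{m_1\cdots m_{2r}=m\\ m_{r+1},\dots,m_{2r}\leq(2X)^{1/5}}}
 (\log m_1)\,\mu(m_{r+1})\cdots\mu(m_{2r}).
\]
Restrict each variable to a range \(M_i\leq m_i<2M_i\), where \(M_i\geq1\)
is a power of two. Then \(F\) becomes a linear combination, with bounded
coefficients, of \(O(\LL^{10})\) sums
\[
 f(\alpha)=\sum_{\substack{M_i\leq m_i<2M_i\\1\leq i\leq 2r}}
 g_1(m_1)\cdots g_{2r}(m_{2r})\,
 \omega(m_1\cdots m_{2r})\,e(m_1\cdots m_{2r}\alpha).
\]
Here \(M=M_1\cdots M_{2r}\leq2X\), each \(g_i\) is \(O(\LL)\), and \(g_i\) is
\(1\) or \(\log\) whenever \(M_i>(2X)^{1/5}\). It suffices to prove the
stated bound for \(\int_\mm|KfF|\).

\paragraph{Short sums and linear sums.}
If \(M\leq X^{2/3}\), then trivially \(f\lessapprox X^{2/3}\). Suppose next
that \(M>X^{2/3}\) and \(M_i>M^{1/3}\) for some \(i\). Then
\(M_i>X^{2/9}>(2X)^{1/5}\), so \(g_i\) is \(1\) or \(\log\). The product
\(l\) of the other variables is at most \(L=2^{10}X^{2/3}\). Partial
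summation over \(m_i\) and the divisor bound give
\[
 f(\alpha)\lessapprox\sum_{l\leq L}\min\left(\frac Xl,\frac1{\|l\alpha\|}\right).
\]
By Dirichlet's theorem, each \(\alpha\in\mm\) satisfies
\(|\alpha-a/q|\leq P/(qX)\leq q^{-2}\) for some reduced fraction with
\(P<q\leq X/P\). By \cite[Lemma~2.2]{Vaughan}, the last sum is then
\(O((X/q+L+q)\LL)\). So in both cases \(f\lessapprox X^{2/3}\) on \(\mm\).
Cauchy's inequality and \eqref{eq:parseval} now give
\[
 \int_\mm|KfF|\lessapprox X^{2/3}\cdot\|z\|_2\cdot X^{1/2}=X^{7/6}\|z\|_2.
\]

\paragraph{Bilinear sums.}
It remains to consider \(M>X^{2/3}\) with every \(M_i\leq M^{1/3}\). Apply
Lemma~\ref{lem:subsum} to the numbers \(\log M_i/\log M\). Some of the
\(M_i\) then have a product in \([M^{1/5},M^{1/3}]\). Let \(k\) be the
product of the corresponding variables, and \(l\) the product of the others.
The range of \(k\) splits into at most ten intervals \([A,2A)\), where \(A\)
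is an integer and
\begin{equation}\label{eq:Arange}
 M^{1/5}\leq A\ll M^{1/3},\qquad l\ll M/A.
\end{equation}
We separate the variables by Mellin inversion:
\[
 \omega(kl)=\frac1{2\pi}\int_{\mathbb R}W(it,0)k^{-it}l^{-it}\dd t,\qquad
 W(it,0)\ll\frac{\LL}{1+t^2}.
\]
By the divisor bound, it is therefore enough to estimate \(\int_\mm|KBF|\)
for a sum \(B\) as in Lemma~\ref{lem:bilinear} with \(\|y\|_2^2\ll M/A\).

Apply that lemma with \(Y=jX\) and \(H=F\mathbf1_\mm\). Since
\(A>X^{2/15}\), the integers \(s\leq jX/A\) are at most \(X\), and they
satisfy \(sX^{-4/5}\ll X^{1/5}/A\). Hence \eqref{eq:parseval} and
Lemma~\ref{lem:one} give
\begin{equation}\label{eq:typeII}
 \left(\int_\mm|KBF|\right)^2\lessapprox
 MAX\|z\|_2^2+MX^{1-2\kappa}\left(1+\frac{X^{1/5}}A\right)\|z\|_1^2.
\end{equation}
By \eqref{eq:Arange}, we have \(MA\ll X^{4/3}\) and
\(MX^{1/5}/A\leq M^{4/5}X^{1/5}\ll X\). So the right side of
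\eqref{eq:typeII} is \(O(X^{7/3}\|z\|_2^2+X^{2-2\kappa}\|z\|_1^2)\), as
required.
\end{proof}

\subsection{Counting the exceptions}

Let \(z_n\) be the sign of \(\Delta(n)\) for \(n\in\EE\), and let \(z_n=0\)
otherwise. Lemma~\ref{lem:major} gives
\begin{equation}\label{eq:dual}
 \sum_{n\in\EE}|\Delta(n)|=\sum_nz_n\Delta(n)
 \lessapprox\int_\mm|F(\alpha)|^2|K(\alpha)|\dd\alpha+X^{1-\kappa}|\EE|.
\end{equation}
Both \(\|z\|_1\) and \(\|z\|_2^2\) are at most \(|\EE|\), so
Proposition~\ref{prop:minor} proves \eqref{eq:main}.

Now let \(\EE\) consist of the \(n\in(X/2,X]\) with
\(|\Delta(n)|>n^{1-\delta}\). Then
\[
 X^{1-\delta}|\EE|\lessapprox X^{7/6}|\EE|^{1/2}+X^{1-\kappa}|\EE|.
\]
As \(\delta<\kappa\), the last term can be absorbed on the left, and
\(|\EE|\lessapprox X^{1/3+2\delta}\). Replacing \(X\) by \(X/2,X/4,\dots\)
and adding gives \eqref{eq:count}. The bound for \(E(X)\) follows from
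\eqref{eq:compare} with \(\delta\) small. This proves
Theorem~\ref{thm:main}. Corollary~\ref{cor:main} follows because
\(\kappa(7/8)=1/200\) and \(\kappa(1/2)=1/10\).

\section{Refinements under further hypotheses}

\subsection{Moments under GRH}

We prove Theorem~\ref{thm:moment}. Here \(\kappa=1/10\). Fix a small
\(\eta>0\). For \(U\geq X^{9/10+\eta}\), let \(\EE_U\) be the set of
\(n\leq X\) with \(U<|\Delta(n)|\leq2U\). Apply \eqref{eq:main} to \(\EE_U\)
and absorb its last term as before. This gives
\(|\EE_U|\lessapprox X^{7/3}U^{-2}\). The set is empty unless
\(U\ll X\LL^2\), so
\[
 \sum_{n\in\EE_U}|\Delta(n)|^p\lessapprox X^{7/3}U^{p-2}\lessapprox X^{p+1/3}.
\]
There are \(O(\LL)\) dyadic values of \(U\) to consider. By \eqref{eq:HL},
the integers with \(|\Delta(n)|\leq X^{9/10+\eta}\) contribute
\[
 \lessapprox X^{(9/10+\eta)(p-2)+5/2}=X^{p+1/2-(p-2)/10+(p-2)\eta}.
\]
For \(p\geq11/3\) we have \(1/2-(p-2)/10\leq1/3\). Since \(\eta\) is
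arbitrary, the theorem follows.

\subsection{Sets with few additive relations}

We prove Theorem~\ref{thm:thin}. Take \(K\) as in \eqref{eq:dual}. The
coefficients of \(K^j\) are supported in \([1,jX]\). Their absolute values
sum to at most \(|\EE|^j\), and their squares sum to at most \(T_j(\EE)\).
H\"older's inequality and Proposition~\ref{prop:minor}, applied to \(K^j\),
give
\begin{align*}
 \int_\mm|F|^2|K|
 &\leq\left(\int_0^1|F|^2\right)^{1-1/j}
      \left(\int_\mm|F|^2|K|^j\right)^{1/j}\\
 &\lessapprox X^{1+1/(6j)}T_j(\EE)^{1/(2j)}+X^{1-\kappa/j}|\EE|.
\end{align*}
Together with \eqref{eq:dual}, this proves the theorem.

As an example, let \(\EE\) consist of values of a fixed polynomial
\(\phi\in\mathbb Z[x]\) of degree at least two. If
\(\phi(m)-\phi(m')=t\neq0\), then \(m-m'\) divides \(t\), and each value of
\(m-m'\) leaves \(O(1)\) choices for \(m\). Hence
\(T_2(\EE)\lessapprox|\EE|^2\). For \(\delta<\kappa/2\), it follows as above
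that only \(O(X^{1/6+2\delta+\varepsilon})\) of the values
\(n\in[1,X]\) of \(\phi\) have \(|\Delta(n)|>n^{1-\delta}\). Taking
\(\delta\) small, we get \(O(N^{1/3+\varepsilon})\) exceptions among the
first \(N\) values of a quadratic, and \(O(N^{1/2+\varepsilon})\) for a
cubic. Alth\"ofer, Chen, Perelli, and Pintz \cite{ACPP}, who combine
H\"older's inequality with \cite{LL}, have the exponents \(1/2\) and \(5/8\).

\subsection{Numerical consequences}

The table lists the exceptional-set exponents, with \(\varepsilon\) omitted.
In Theorem~\ref{thm:main} the zero boundary affects only the admissible
range \(\delta<\kappa\).

\begin{center}
\begin{tabular}{@{}ccccc@{}}
\toprule
\(\theta\) & Pintz--Alth\"ofer & Li--Liu & Theorem~\ref{thm:main}
 & \(\kappa(\theta)\)\\
\midrule
\(11/12\) & \(7/12\)  & ---     & \(1/3\) & \(1/300\)\\
\(7/8\)   & \(7/12\)  & \(1/2\) & \(1/3\) & \(1/200\)\\
\(2/3\)   & \(7/12\)  & \(1/2\) & \(1/3\) & \(1/75\)\\
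\(7/12\)  & \(28/51\) & \(1/2\) & \(1/3\) & \(1/60\)\\
\(1/2\)   & \(1/2\)   & \(1/2\) & \(1/3\) & \(1/10\)\\
\bottomrule
\end{tabular}
\end{center}

\section{Comparison with the conjectured bound}

One expects \(E_\delta(X)\) to be bounded for every \(\delta<1/2\). We do not
prove this, nor the weaker statement that the formula has
\(O(X^\varepsilon)\) exceptions. The argument stops at \(1/3\) even under
GRH, for the following reason. The bilinear estimate \eqref{eq:typeII}
handles a factor of size \(A\) only if \(|\EE|>A\). The linear estimate
handles a variable of size \(A\) with smooth coefficients only if
\(|\EE|>X/A^2\). For a product of three such variables, each of size
\(X^{1/3}\), both conditions read \(|\EE|>X^{1/3}\). A smaller exponent for
the asymptotic formula by this route would need a new estimate for that
ternary divisor sum.

\section{AI-use declaration}

This paper was written by Claude, an AI system made by Anthropic. Its
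arguments have not been formalized. The zero-free theorems in
\cite{OAI,Banks,Liu} were not checked here. They serve only to supply the
hypotheses stated in the theorems above.

\begin{thebibliography}{99}

\bibitem{ACPP}
I.~Alth\"ofer, D.~Chen, A.~Perelli, and J.~Pintz,
\emph{The exceptional set of Goldbach numbers among polynomial values},
arXiv:2611.09386.

\bibitem{Banks}
W.~D. Banks,
\emph{The Alp\"oge--Claude proof of the Riemann hypothesis},
arXiv:2612.09198.

\bibitem{BKW}
J.~Br\"udern, K.~Kawada, and T.~D. Wooley,
\emph{Additive representation in thin sequences, II: the binary Goldbach
problem}, Mathematika \textbf{47} (2000), 117--125.

\bibitem{CGL}
B.~Chen, V.~Gupta, and Y.~C. Li,
\emph{Large value estimates for Dirichlet polynomials with characters and
zero density of Dirichlet \(L\)-functions}, arXiv:2507.08296.

\bibitem{HL}
G.~H. Hardy and J.~E. Littlewood,
\emph{Some problems of `Partitio Numerorum' (V): a further contribution to
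the study of Goldbach's problem},
Proc. London Math. Soc. (2) \textbf{22} (1924), 46--56.

\bibitem{HB}
D.~R. Heath-Brown,
\emph{Prime numbers in short intervals and a generalized Vaughan identity},
Canad. J. Math. \textbf{34} (1982), 1365--1377.

\bibitem{Huxley}
M.~N. Huxley,
\emph{Large values of Dirichlet polynomials, III},
Acta Arith. \textbf{26} (1975), 435--444.

\bibitem{LL}
H.~Li and Z.~Liu,
\emph{Fourth moments of prime exponential sums and exceptional sets for sums
and differences of primes}, arXiv:2610.26756.

\bibitem{Liu}
B.~Liu,
\emph{On a complete written proof of the Generalized Riemann Hypothesis for
Dirichlet \(L\)-functions}, arXiv:2611.38136.

\bibitem{MRT}
K.~Matom\"aki, M.~Radziwi{\l}{\l}, and T.~Tao,
\emph{Correlations of the von Mangoldt and higher divisor functions I. Long
shift ranges}, Proc. London Math. Soc. (3) \textbf{118} (2019), 284--350.

\bibitem{MPR}
J.~Maynard, M.~Pandey, and M.~Radziwi{\l}{\l},
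\emph{Exponential sums over primes}, arXiv:2608.14777.

\bibitem{Mikawa}
H.~Mikawa,
\emph{On prime twins}, Tsukuba J. Math. \textbf{15} (1991), 19--29.

\bibitem{Montgomery}
H.~L. Montgomery,
\emph{Topics in Multiplicative Number Theory},
Lecture Notes in Math. 227, Springer, 1971.

\bibitem{MV}
H.~L. Montgomery and R.~C. Vaughan,
\emph{The exceptional set in Goldbach's problem},
Acta Arith. \textbf{27} (1975), 353--370.

\bibitem{MVbook}
H.~L. Montgomery and R.~C. Vaughan,
\emph{Multiplicative Number Theory I. Classical Theory},
Cambridge University Press, 2007.

\bibitem{OAI}
OpenAI,
\emph{The quasi-Riemann hypothesis: a zero-free half-plane \(\Rea s>7/8\)},
preprint, 30 September 2026, \url{https://github.com/openai/math}.

\bibitem{PP}
A.~Perelli and J.~Pintz,
\emph{On the exceptional set for Goldbach's problem in short intervals},
J. London Math. Soc. (2) \textbf{47} (1993), 41--49.

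\bibitem{Pintz}
J.~Pintz,
\emph{A new explicit formula in the additive theory of primes with
applications II. The exceptional set in Goldbach's problem},
arXiv:1804.09084.

\bibitem{PA}
J.~Pintz and I.~Alth\"ofer,
\emph{The Goldbach exceptional set: an exponent of \(7/12\) and conditional
refinements}, arXiv:2610.15559.

\bibitem{Vaughan}
R.~C. Vaughan,
\emph{The Hardy--Littlewood Method}, 2nd ed.,
Cambridge University Press, 1997.

\end{thebibliography}
\end{document}
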